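\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Mp}{\mathcal{M}^+(\R^d)}
\newcommand{\de}{\mathrm{d}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}

\title[Kolmogorov operators and the Mitter conjecture]{Lie algebras of Kolmogorov operators in nonlinear filtering: a proof of the Mitter conjecture}
\author{Claude}
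\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Kolmogorov operator associated to the Zakai equation is built from linear vector fields on a space of measures. The Lie algebra they generate is the estimation algebra of the filtering problem. We prove the Mitter conjecture: if this algebra is finite-dimensional, then every function in it is affine. The result holds in every dimension, for every smooth drift and without rank conditions, and it extends to correlated noise with constant coefficients.

It follows that, for independent noises and a non-affine observation function, the Kolmogorov equation has no finite-dimensional realization at a generic measure. We also classify the finite-dimensional estimation algebras with Lipschitz coefficients.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask when the backward Kolmogorov equation of a filtering problem, which is posed on a space of measures, is generated by a finite-dimensional Lie algebra. Our principal result is a proof of the Mitter conjecture on this algebra, in every dimension and for every smooth drift.

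Consider a signal $X$ in $\R^d$ and an observation $Y$ in $\R^m$ given by
\begin{equation}\label{eq:model}
\de X_t=f(X_t)\,\de t+\sigma\,\de W_t+\bar\sigma\,\de W'_t,\qquad \de Y_t=h(X_t)\,\de t+\de W'_t,
\end{equation}
where $W,W'$ are independent Brownian motions. The unnormalized filter solves the Zakai equation (see \cite{BC})
\[
\de\rho_t(\psi)=\rho_t(A\psi)\,\de t+\sum_{i=1}^m\rho_t(B_i\psi)\,\de Y^i_t .
\]
Here $A$ is the generator of the signal, $B_i=s_i\cdot\nabla+h_i$, and $s_i$ is the $i$-th column of $\bar\sigma$. Martini \cite{Ma} studied the associated backward equation $\partial_su+\mathcal Lu=0$ on the space $\Mp$ of finite positive measures, where
\begin{equation}\label{eq:kolm}
\mathcal Lu(\mu)=\mu\big(A\,\delta_\mu u(\mu)\big)+\frac12\sum_{i=1}^m\mu\otimes\mu\big((B_i\otimes B_i)\,\delta^2_\mu u(\mu)\big)
\end{equation}
and $\delta_\mu$ is the linear functional derivative. A differential operator $P$ on $\R^d$ defines a linear vector field $\V_Pu(\mu)=\mu(P\delta_\mu u(\mu))$, and $\mathcal L$ has the H\"ormander form
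\begin{equation}\label{eq:horm}
\mathcal L=\V_L+\frac12\sum_{i=1}^m\V_{B_i}^2,\qquad L=A-\frac12\sum_{i=1}^mB_i^2 .
\end{equation}
The Lie algebra $\E$ generated by $L,B_1,\dots,B_m$ therefore governs whether the equation can be confined to finite-dimensional families of measures, as it can for the Kalman--Bucy and Bene\v s \cite{Be} filters.

This is the estimation algebra introduced by Brockett and Clark \cite{BrC} and by Mitter \cite{Mi}; see \cite{Mar,WY} for surveys. At the 1983 International Congress, Brockett \cite{Br} proposed to classify the finite-dimensional ones. Suppose that $\bar\sigma=0$ and that $\E$ is finite-dimensional. Ocone \cite{Oc} proved that every function in $\E$ is a polynomial of degree at most two. The \emph{Mitter conjecture} asserts that degree two never occurs. In its weaker form it says that $h$ is affine, and in its stronger form that every function in $\E$ is affine.

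Many cases are known. The function $h$ is affine when the drift is analytic with bounded derivatives of orders one to three \cite{Wo}, when it is a gradient \cite{TWY}, and when its curl is constant \cite{Ya}. The stronger form holds for algebras of maximal rank, that is, those containing $d$ affine functions with independent gradients \cite{CY,YH}. It also holds for $d=2$ \cite{WuY}, and for $d=3$ and rank two \cite{SY}. Rank $d-1$ with constant curl is treated in \cite{YJY}. As far as we know, every earlier result restricts the dimension, the rank or the drift.

Our first result, Theorem \ref{thm:mitter}, removes all these restrictions. It states that, for smooth $f,h$ and constant $\sigma,\bar\sigma$ with $\sigma$ invertible,
\[
\dim\E<\infty\quad\Longrightarrow\quad\text{every function in $\E$ is affine.}
\]
In Corollary \ref{cor:real} we deduce that, if $\bar\sigma=0$ and $h$ is not affine, then no choice of the drift makes \eqref{eq:kolm} reducible to finite dimensions at a generic measure. Our second result, Theorem \ref{thm:class}, gives a necessary and sufficient normal form for $\dim\E<\infty$ when the coefficients are Lipschitz, in every dimension and rank. It extends the structure theorem of Wong \cite{Wo}.

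The earlier proofs determine the curl of $f$ through explicit commutator computations. We proceed differently. A quadratic function in $\E$ produces a copy of $\mathfrak{sl}_2(\R)$, and hence a grading of $\E$. We control this grading through the Hamiltonian flows of principal symbols, using that the kinetic energy stays nonnegative along them. The identity $A1=0$ then excludes quadratic terms in the generators $B_i$, and an argument with the Killing form gives a contradiction.

Some ingredients have precedents. Euler operators are used in \cite{WuY}, and the obstruction coming from $A1=0$ is used in \cite{TWY,Ya,WuY}. Our version of that obstruction is a time-dependent form of the Donsker--Varadhan inequality \cite{DV}. Lemma \ref{lem:cone} rests on a known fact about invariant cones in nilpotent Lie algebras \cite{HHL}.

We do not solve Brockett's problem for drifts that are not Lipschitz. Example \ref{ex:twist} shows that further algebras occur there. Nor do we settle, for such drifts, the related conjecture of Levine that all operators in a finite-dimensional $\E$ have order at most two.

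The paper is organized as follows. Section \ref{sec:alg} introduces the estimation algebra, and Section \ref{sec:ham} contains two results on Poisson brackets. In Section \ref{sec:quad} we describe the algebras that contain a quadratic function, and in Section \ref{sec:mitter} we show that they do not exist. Section \ref{sec:class} contains the classification.

\subsection{Notation and preliminaries}
All differential operators have smooth real coefficients. We identify a function with the operator of multiplication by it. Points of $\R^d$ are denoted by $z$ and covectors by $p$.

If $P=\sum_{|\alpha|\le r}a_\alpha\partial^\alpha$, we write $\sym_r(P)=\sum_{|\alpha|=r}a_\alpha(z)p^\alpha$ for its symbol of order $r$. If $P,P'$ have orders at most $r,r'$, then $[P,P']$ has order at most $r+r'-1$, and
\[
\sym_{r+r'-1}[P,P']=\{\sym_rP,\sym_{r'}P'\},\qquad \{a,a'\}=\nabla_pa\cdot\nabla_za'-\nabla_za\cdot\nabla_pa' .
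\]
We use $\ad$ for both brackets. The Hamiltonian flow $\Phi_t$ of $a$ satisfies $\frac{\de}{\de t}a'\circ\Phi_t=\{a,a'\}\circ\Phi_t$. Hence, if $(\ad a)^{n+1}a'=0$, then
\begin{equation}\label{eq:flow}
a'\circ\Phi_t=\sum_{j=0}^n\frac{t^j}{j!}(\ad a)^ja'
\end{equation}
as long as the trajectory exists. A flow is \emph{complete} if all its trajectories exist for all $t\in\R$.

\section{The Kolmogorov operator and its Lie algebra}\label{sec:alg}

In this section we fix the setting and recall Ocone's theorem. All our statements concern differential operators, so no assumption on the solvability of \eqref{eq:model} is needed.

\begin{hypotheses}\label{hp}
The mappings $f\colon\R^d\to\R^d$ and $h\colon\R^d\to\R^m$ are of class $\mathrm C^\infty$. The matrices $\sigma\in\R^{d\times d}$ and $\bar\sigma\in\R^{d\times m}$ are constant, and $\sigma$ is invertible.
\end{hypotheses}

These hypotheses are in force throughout. After a linear change of variables we may take $\sigma$ to be the identity. Then $A=\frac12\Delta+\frac12\sum_i(s_i\cdot\nabla)^2+f\cdot\nabla$, and the operator $L$ in \eqref{eq:horm} is
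\begin{equation}\label{eq:L}
L=\frac12\Delta+b\cdot\nabla+c,\qquad b=f-\sum_ih_is_i,\qquad c=-\frac12\sum_i(h_i^2+s_i\cdot\nabla h_i).
\end{equation}

Let $u(\mu)=g(\mu(\psi_1),\dots,\mu(\psi_n))$ be a cylindrical function, with $g$ smooth and $\psi_j\in\mathrm C_c^\infty(\R^d)$. The chain rule gives
\[
\V_P\V_{P'}u(\mu)=\mu\big(PP'\delta_\mu u\big)+\mu\otimes\mu\big((P\otimes P')\delta_\mu^2u\big).
\]
This proves \eqref{eq:horm}, and it shows that $[\V_P,\V_{P'}]=\V_{[P,P']}$.

\begin{definition}
The \emph{estimation algebra} $\E$ is the real Lie algebra generated by $L,B_1,\dots,B_m$.
\end{definition}

\begin{remark}
The usual definition uses the formal adjoints of these operators. The map $P\mapsto-P^*$ is a Lie algebra isomorphism which preserves orders and changes the sign of functions. The two definitions are therefore equivalent for our purposes.
\end{remark}

Let $\G$ be the linear span of the symbols $\sym_r(P)$, for $r\ge0$ and $P\in\E$ of order at most $r$. It is closed under the Poisson bracket and contains $H=|p|^2/2$. If $\E$ is finite-dimensional, then so is $\G$.

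Part (i) of the next lemma is due to Ocone \cite{Oc}. Part (ii) is a standard consequence. We include the short proofs.

\begin{lemma}\label{lem:ocone}
Let $\E$ be finite-dimensional.
\begin{enumerate}
\item[(i)] Every function in $\E$ is a polynomial of degree at most two.
\item[(ii)] Suppose that $\E$ contains a function of degree two. Then there are Euclidean coordinates $z=(x,y)\in\R^k\times\R^{d-k}$, with $k\ge1$, such that $q=|x|^2/2$ belongs to $\E$, and every function in $\E$ is the sum of a quadratic form in $x$ and an affine function of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\varphi\in\E$ is a function, then $(\ad H)^n\varphi=(p\cdot\nabla)^n\varphi$ is a symbol of order $n$ in $\G$. It vanishes for large $n$, so $\varphi$ is a polynomial. The functions in $\E$ are closed under the product
\[
\varphi\circ\varphi'=[[L,\varphi],\varphi']=\nabla\varphi\cdot\nabla\varphi' .
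\]
If $\varphi$ has degree $r\ge3$, then $\varphi\circ\varphi$ has degree $2r-2>r$. Iterating contradicts $\dim\E<\infty$, and (i) follows.

The Hessians of the functions in $\E$ thus form a space of symmetric matrices closed under $(S,S')\mapsto SS'+S'S$. Let $S_1,\dots,S_n$ be a basis. The orthogonal projection $\Pi$ onto the sum of their ranges is a polynomial without constant term in $\sum_jS_j^2$. It is therefore the Hessian of some $\varphi\in\E$.

Let $x$ be coordinates on the range of $\Pi$. After a translation, $\varphi=|x|^2/2+\beta\cdot y+\mathrm{const}$. Then $\varphi'=\varphi\circ\varphi=|x|^2+|\beta|^2$ and $\varphi'\circ\varphi'=4|x|^2$ belong to $\E$.
\end{proof}

For a smooth function $\Lambda$, we call $P\mapsto e^{-\Lambda}Pe^{\Lambda}$ a \emph{gauge transformation}. It preserves brackets, principal symbols and functions. It also preserves the form $L=\frac12\Delta+b\cdot\nabla+c$, replacing $b$ by $b+\nabla\Lambda$. In the new gauge $B_i=s_i\cdot\nabla+\chi_i$ for some functions $\chi_i$, and the identity $A1=0$ becomes
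\begin{equation}\label{eq:markov}
\Big(L+\frac12\sum_iB_i^2\Big)e^{\phi}=0,\qquad \phi=-\Lambda .
\end{equation}

\section{Nilpotent algebras of Hamiltonians}\label{sec:ham}

Here we work with functions of $(x,\xi)\in\R^k\times\R^k$. We set $H_x=|\xi|^2/2$ and $q=|x|^2/2$, so that $\{H_x,q\}=x\cdot\xi$. The results of this section will bound the weights that can occur in $\E$.

\begin{lemma}\label{lem:cone}
Let $a\ge0$ and $g$ be smooth functions with complete Hamiltonian flows. If they generate a nilpotent Lie algebra $\mathfrak n$, then $\{a,\{a,g\}\}=0$.
\end{lemma}

\begin{proof}
The algebra $\mathfrak n$ is finite-dimensional. Let $\mathcal C$ be the closed convex cone of its nonnegative elements. The linear automorphisms of $\mathfrak n$ that map $\mathcal C$ onto itself form a closed group. Hence the elements $w\in\mathfrak n$ with $e^{t\ad w}\mathcal C=\mathcal C$ for all $t\in\R$ form a Lie subalgebra. By \eqref{eq:flow} and completeness, this subalgebra contains $a$ and $g$, so it equals $\mathfrak n$. In particular $\mathfrak j=\mathcal C-\mathcal C$ is an ideal, and it contains $a$.

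We claim that $\mathfrak j$ is abelian. Otherwise, since it is nilpotent, there is a non-central $w\in\mathfrak j$ such that $\{w,\mathfrak j\}$ lies in the center of $\mathfrak j$. For every $a'\in\mathcal C$ and every $t\in\R$ we then have
\[
0\le e^{t\ad w}a'=a'+t\{w,a'\}.
\]
Thus $\{w,a'\}=0$. Since $\mathcal C$ spans $\mathfrak j$, the element $w$ is central, a contradiction. The lemma follows because $a$ and $\{a,g\}$ belong to $\mathfrak j$.
\end{proof}

\begin{proposition}\label{prop:hw}
Let $g$ be a polynomial with $\{q,g\}=0$ and $\{x\cdot\xi,g\}=jg$, where $j\ge2$. If $H_x$ and $g$ generate a nilpotent Lie algebra, then $g=0$.
\end{proposition}

\begin{proof}
Along the flow of $g$, the quantity $|x|^2$ is constant, and $|\xi|^2$ is a polynomial in time by \eqref{eq:flow}. This flow is therefore complete, and so is that of $H_x$. Lemma \ref{lem:cone} gives $(\ad H_x)^2g=0$. On the other hand, the Jacobi identity gives
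\[
\{q,\{H_x,g\}\}=-jg,\qquad \{q,(\ad H_x)^2g\}=-2(j-1)\{H_x,g\}.
\]
Hence $2j(j-1)g=(\ad q)^2(\ad H_x)^2g=0$.
\end{proof}

\section{Estimation algebras containing a quadratic function}\label{sec:quad}

Throughout this section we suppose that
\begin{equation}\label{eq:Q}\tag{Q}
\text{$\E$ is finite-dimensional and contains a function of degree two.}
\end{equation}
We use the coordinates $z=(x,y)$ of Lemma \ref{lem:ocone}, and we split $p=(\xi,\zeta)$, $b=(b^x,b^y)$ and $s_i=(s_i^x,s_i^y)$ accordingly. We set $H_y=|\zeta|^2/2$. If $k=d$, all the terms involving $y$ are absent.

\subsection{The grading}
We apply the gauge transformation given by
\[
\Lambda(x,y)=-\int_0^1x\cdot b^x(tx,y)\,\de t,
\]
and we keep the same notation for the transformed operators. Since $x\cdot\nabla_x\Lambda=-x\cdot b^x$, the new drift satisfies
\begin{equation}\label{eq:radial}
x\cdot b^x(x,y)=0,\qquad\text{and hence}\qquad b^x(0,y)=0 .
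\end{equation}
Consequently $\E$ contains
\[
Z=[L,q]=x\cdot\nabla_x+k/2 .
\]
We say that $P$ has \emph{weight} $j$ if $[Z,P]=jP$. Thus $x$ has weight $1$, $\nabla_x$ has weight $-1$, and $y,\nabla_y$ have weight $0$. Weights of symbols are defined in the same way. We denote by $\E_j$ the space of elements of $\E$ of weight $j$.

\begin{lemma}\label{lem:grading}
The coefficients of the elements of $\E$ are polynomial in $x$, and $\E=\bigoplus_{j\in\mathbb Z}\E_j$. Moreover,
\[
L=N+\sum_{j\ge0}L_j,\qquad N=\tfrac12\Delta_x\in\E_{-2},\qquad L_j\in\E_j,
\]
where $\sym_2(L_0)=H_y$, and $L_j$ has order at most one for $j\ge1$.
\end{lemma}

\begin{proof}
The operator $\ad Z$ acts on a term $a\,\partial_x^\alpha\partial_y^\beta$ by replacing $a$ with $(x\cdot\nabla_x-|\alpha|)a$. Since $\E$ is finite-dimensional, every coefficient $a$ of an element of $\E$ satisfies $\pi(x\cdot\nabla_x)a=0$ for some nonzero polynomial $\pi$.

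Each homogeneous term of the Taylor expansion of $a$ in $x$ satisfies the same equation, and hence so does each Taylor remainder $a_n=O(|x|^n)$. Take $n$ larger than the real parts of the roots of $\pi$. The function $t\mapsto a_n(tx,y)$ solves the Euler equation $\pi(t\frac{\de}{\de t})w=0$ for $t>0$, and it is $O(t^n)$ at $0$. It therefore vanishes, and $a$ is polynomial in $x$.

It follows that $\ad Z$ is diagonalizable on $\E$, with integer eigenvalues. The components of $L$ have the stated form by \eqref{eq:radial}.
\end{proof}

We have $[N,q]=Z$, $[Z,q]=2q$ and $[Z,N]=-2N$. Thus $\E$ is a finite-dimensional module over the copy of $\mathfrak{sl}_2(\R)$ spanned by $q,Z,N$. Notice also that $H_x$ and $H_y$ belong to $\G$ separately.

\subsection{Elements of weight at least two}

\begin{proposition}\label{prop:weights}
We have $\E_j=0$ for $|j|\ge3$, and every element of $\E_2$ is a quadratic form in $x$.
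\end{proposition}

\begin{proof}
It suffices to prove that every element of weight at least two is a function. The statement then follows from Lemma \ref{lem:ocone} and from the symmetry of the weights in an $\mathfrak{sl}_2$-module. We argue by contradiction, in two steps.

\emph{First step.} Suppose that $\G$ contains a nonzero symbol $a$ of order $r\ge1$ and weight $j\ge2$. The operator $\ad q$ raises the weight by two and lowers the order by one. By Lemma \ref{lem:ocone}, there is no nonzero function of weight at least four in $\E$. Replacing $a$ by its last nonzero iterate under $\ad q$, we may therefore assume that $\{q,a\}=0$, still with $r\ge1$ and $j\ge2$.

An iterated bracket of $\alpha$ copies of $H_x$ and $\beta$ copies of $a$ has order $\alpha+(r-1)\beta+1$ and weight $j\beta-2\alpha$. Orders and weights are bounded in $\G$. Hence all such brackets vanish when $\alpha+\beta$ is large.

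\emph{Second step.} The symbol $a$ is a polynomial in $(x,\xi)$ with coefficients depending on $(y,\zeta)$. Let $a_0$ be its nonzero homogeneous part of lowest degree $d_0$ in $(x,\xi)$. We split the Poisson bracket as $\{\cdot,\cdot\}_x+\{\cdot,\cdot\}_y$. The first term lowers the degree in $(x,\xi)$ by two, while the second preserves it.

Consider an iterated bracket as in the first step. Its part of degree $2\alpha+d_0\beta-2(\alpha+\beta-1)$ is the same iterated bracket of $H_x$ and $a_0$, computed with $\{\cdot,\cdot\}_x$ alone. So these brackets also vanish when $\alpha+\beta$ is large. In the same way, $\{q,a_0\}=0$.

Fix $(y,\zeta)$ such that $g=a_0(\cdot,\cdot,y,\zeta)$ is not the zero polynomial. Then $g$ has weight $j$, it commutes with $q$, and together with $H_x$ it generates a nilpotent Lie algebra. This contradicts Proposition \ref{prop:hw}.
\end{proof}

\subsection{Elements of weight one}
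Let $\mathcal F$ be the space of elements of $\E_1$ of order at most one. We first describe their symbols, and then we show that $\mathcal F$ is all of $\E_1$.

\begin{lemma}\label{lem:one}
Let $U\in\mathcal F$ and $u=\sym_1(U)$. Then $\{H_y,u\}=0$ and $(\ad u)^3H_x=0$. Moreover,
\begin{equation}\label{eq:u}
u=v(x)\cdot\xi+\big(K(x)y+\tau(x)\big)\cdot\zeta,
\end{equation}
where $x\cdot v(x)=0$ and the matrix $K(x)$ is antisymmetric.
\end{lemma}

\begin{proof}
Write $u=v(x,y)\cdot\xi+w(x,y)\cdot\zeta$. Since $[U,q]\in\E_3=0$, we have $x\cdot v=0$. The symbols $(\ad u)^2H_y$ and $(\ad u)^4H_x$ have order two and weight two, so they vanish by Proposition \ref{prop:weights}. Let $\Phi_t$ be the flow of $u$. By \eqref{eq:flow}, $H_x\circ\Phi_t$ is a polynomial of degree at most three in $t$, and
\begin{equation}\label{eq:Hy}
0\le H_y\circ\Phi_t=H_y+tS,\qquad S=\{u,H_y\}=-\xi\cdot(\zeta\cdot\nabla_y)v-\zeta\cdot(\zeta\cdot\nabla_y)w .
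\end{equation}
The flow is linear in the covector, so its lifetime depends only on the base point. For small $t\ne0$, inequality \eqref{eq:Hy} holds for all $(\xi,\zeta)$, and its right-hand side is affine in $\xi$. Hence $\nabla_yv=0$. In particular, $x$ moves on a sphere, independently of $y$.

We claim that $\Phi_t$ is complete. Suppose that a trajectory $z_t=(x_t,y_t)$ of the vector field $(v,w)$ has a finite maximal time $T>0$. Let $(\xi_t,\zeta_t)$ be the covector with initial value $(0,\zeta_0)$, where $|\zeta_0|=1$. Since $\nabla_yv=0$, the component $\zeta_t$ solves a closed linear equation. Thus $\zeta_t=M_t\zeta_0$, with $M_t$ invertible.

By \eqref{eq:Hy}, the function $t\mapsto|M_t\zeta_0|^2$ is affine, equal to $1$ at $t=0$, and positive on $[0,T)$. It is therefore at least $1-t/T$, which gives
\[
\|M_t^{-1}\|\le(1-t/T)^{-1/2}.
\]
Next, $u$ is conserved, $|x_t|$ is constant, and $|\xi_t|^2$ is a polynomial in $t$ whose coefficients are continuous in $\zeta_0$. Hence
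\[
w(z_t)\cdot M_t\zeta_0=u(z_0,0,\zeta_0)-v(x_t)\cdot\xi_t
\]
is bounded, uniformly in $t<T$ and $|\zeta_0|=1$. We obtain $|\dot y_t|=|w(z_t)|\le C(1-t/T)^{-1/2}$. This bound is integrable, so $z_t$ stays bounded, contrary to the maximality of $T$. Negative times are treated by replacing $u$ with $-u$.

Now \eqref{eq:Hy} holds for all $t\in\R$, so $S=0$. This says that $w(x,\cdot)$ is a Killing field of $\R^{d-k}$, which gives \eqref{eq:u}. Finally, the polynomial $H_x\circ\Phi_t$ is nonnegative on $\R$, so its cubic coefficient vanishes.
\end{proof}

\begin{proposition}\label{prop:one}
Every element of $\E_1$ has order at most one.
\end{proposition}

\begin{proof}
Let $\mathcal F^-$ be the space of elements of $\E_{-1}$ of order at most two, and set
\[
\mathfrak m=\{P\in\E_0:[P,\mathcal F]\subset\mathcal F\},\qquad \E'=\E_{-2}\oplus\mathcal F^-\oplus\mathfrak m\oplus\mathcal F\oplus\E_2 .
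\]
We prove that $\E'$ is a subalgebra containing the generators of $\E$. Then $\E'=\E$, and the proposition follows.

\emph{First step.} By $\mathfrak{sl}_2$ theory and Proposition \ref{prop:weights}, the map $\ad N\colon\E_1\to\E_{-1}$ is a bijection with inverse $-\ad q$, and $\E_{-2}=(\ad N)^2\E_2$. Therefore $\mathcal F^-=[N,\mathcal F]$, and the elements of $\E_{-2}$ have order at most two.

The space $\mathfrak m$ contains every element of $\E_0$ of order at most one. It also contains $L_0$, because $\{H_y,u\}=0$ in Lemma \ref{lem:one}. Hence all the homogeneous components of $L$ and of the first-order operators $B_i$ belong to $\E'$.

\emph{Second step.} Brackets of weight $j$ with $|j|\ge2$ lie in $\E'$ automatically. By the definition of $\mathfrak m$ we have $[\mathfrak m,\mathfrak m]\subset\mathfrak m$ and $[\mathfrak m,\mathcal F]\subset\mathcal F$. Counting orders gives
\[
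[\E_2,\mathcal F^-]\subset\mathcal F,\qquad[\E_{-2},\mathcal F]\subset\mathcal F^-,\qquad[\E_2,\E_{-2}]\subset\mathfrak m .
\]
For $P\in\mathfrak m$ and $U\in\mathcal F$ we have
\[
[P,[N,U]]=[[P,N],U]+[N,[P,U]]\in\mathcal F^- ,
\]
so that $[\mathfrak m,\mathcal F^-]\subset\mathcal F^-$.

It remains to show that $[\mathcal F,\mathcal F^-]\subset\mathfrak m$. This means that $[U,[U',[U'',N]]]$ has order at most one for all $U,U',U''\in\mathcal F$. Its symbol of order two is
\[
\{u,\{u',\{u'',H_x\}\}\},
\]
where $u,u',u''$ are the symbols of order one. These three symbols commute with each other, since $[\mathcal F,\mathcal F]\subset\E_2$ consists of functions. The expression above is thus a symmetric trilinear form. It vanishes on the diagonal by Lemma \ref{lem:one}, and therefore it vanishes identically.
\end{proof}

\section{The Mitter conjecture}\label{sec:mitter}

We now show that \eqref{eq:Q} is impossible. Until the end of the proof of Theorem \ref{thm:mitter} we assume \eqref{eq:Q}, and we keep the coordinates and the gauge of Section \ref{sec:quad}.

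By Lemma \ref{lem:ocone}, the functions in $\E_1$ are linear functions of $x$ alone. By Proposition \ref{prop:weights}, the decomposition of $B_i=s_i\cdot\nabla+\chi_i$ into homogeneous components is then
\begin{equation}\label{eq:B}
B_i=s_i^x\cdot\nabla_x+\big(s_i^y\cdot\nabla_y+\chi_i(0,y)\big)+\alpha_i\cdot x+q_i(x),
\end{equation}
where $\alpha_i\in\R^k$ and $q_i$ is a quadratic form. Each of the four terms belongs to $\E$. The same proposition, applied to $L$, shows that
\begin{equation}\label{eq:deg}
\deg_xb^x\le2,\qquad\deg_xb^y\le1,\qquad\deg_xc\le2 .
\end{equation}

\subsection{The generators have no quadratic part}
So far we have not used the identity \eqref{eq:markov}. It cannot be dispensed with: the operators $\frac12\partial_x^2-\frac12x^2$ and $x^2$ generate a copy of $\mathfrak{sl}_2(\R)$.

\begin{proposition}\label{prop:noquad}
In \eqref{eq:B} we have $q_i=0$ for every $i$.
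\end{proposition}

\begin{proof}
\emph{First step.} Set $w_i=s_i\cdot\nabla\phi+\chi_i$. Dividing \eqref{eq:markov} by $e^\phi$, we find
\begin{equation}\label{eq:ric}
\frac12\Delta\phi+\frac12|\nabla\phi|^2+b\cdot\nabla\phi+c+\frac12\sum_i\big(w_i^2+s_i\cdot\nabla w_i\big)=0 .
\end{equation}
Let $\gamma\colon[-1,1]\to\R^d$ be a closed, piecewise $\mathrm C^1$ curve. Let $g\in\mathrm C_c^\infty(\R^d)$, and put $g_t=g(\cdot-\gamma(t))$. We multiply \eqref{eq:ric} by $g_t^2$ and integrate by parts in $z$. Since $\frac{\de}{\de t}\int g_t^2\phi=\int g_t^2\,\dot\gamma\cdot\nabla\phi$, we obtain
\begin{multline*}
\frac12\int g_t^2\Big(|\nabla\phi|^2+\sum_iw_i^2\Big)+\frac{\de}{\de t}\int g_t^2\phi\\
=\int\Big(g_t\nabla g_t\cdot\nabla\phi+\sum_ig_t(s_i\cdot\nabla g_t)w_i+g_t^2(\dot\gamma-b)\cdot\nabla\phi-g_t^2c\Big).
\end{multline*}
The time derivative integrates to zero because $\gamma$ is closed. We use Young's inequality on the right-hand side, and the bound $\chi_i^2\le2w_i^2+2|s_i|^2|\nabla\phi|^2$ on the left. This gives, for each $i$,
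\begin{equation}\label{eq:DV}
\int_{-1}^1\!\int g_t^2\chi_i^2\,\de z\,\de t\le C\int_{-1}^1\!\int\Big(|\nabla g_t|^2+g_t^2|\dot\gamma-b|^2+g_t^2|c|\Big)\de z\,\de t,
\end{equation}
where $C$ depends only on $\bar\sigma$.

\emph{Second step.} Suppose that $q_i(e)\neq0$ for some unit vector $e\in\R^k$. We choose a curve that travels out to $(Re,0)$ and back, following the drift in the angular direction. Let $R$ be large, and set $r(t)=R(1-|t|)$. By \eqref{eq:radial}, the field $b^x(r\theta,0)/r$ is polynomial in $(r,\theta)$ and tangent to the unit sphere $|\theta|=1$. The equation
\[
\dot\theta(t)=\frac{b^x(r(t)\theta(t),0)}{r(t)},\qquad\theta(0)=e,
\]
therefore has a solution on that sphere for $t\in[-1,1]$. Put $\gamma(t)=(r(t)\theta(t),0)$. This curve is closed, and
\[
\dot\gamma-b(\gamma)=\big(\dot r\theta,\,-b^y(\gamma)\big).
\]

From now on the constants do not depend on $R$. By \eqref{eq:deg} we have $|\dot\gamma-b(\gamma)|\le CR$ and $|\dot\theta|\le CR$. Take $g$ supported in the ball of radius $1/R$ about the origin, with $\int g^2=1$ and $\int|\nabla g|^2\le CR^2$. On the set $\{|x|\le R+1,\ |y|\le1\}$ we have $|\nabla b|+|c|\le CR^2$. Hence $|\dot\gamma-b|\le CR$ on the support of $g_t$, and the right-hand side of \eqref{eq:DV} is at most $CR^2$.

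Now choose $\varepsilon>0$ small and independent of $R$. For $|t|\le\varepsilon/R$ we have $|\theta(t)-e|\le C\varepsilon$, so that $|q_i(\theta(t))|\ge|q_i(e)|/2$, and we also have $r(t)\ge R/2$. For these $t$ and large $R$, \eqref{eq:B} gives $|\chi_i|\ge c_0R^2$ on the support of $g_t$, with $c_0>0$. The left-hand side of \eqref{eq:DV} is then at least $2\varepsilon c_0^2R^3$. Letting $R\to\infty$ gives a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:mitter}
Let Hypotheses \ref{hp} hold, and suppose that the estimation algebra $\E$ is finite-dimensional. Then every function in $\E$ is affine. In particular, if $\bar\sigma=0$, then $h$ is affine.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:ocone}, it suffices to derive a contradiction from \eqref{eq:Q}. Let $\kappa(P,P')=\operatorname{tr}(\ad P\ad P')$ be the Killing form of $\E$. It is invariant, and $\kappa(\E_j,\E_l)=0$ unless $j+l=0$. The space
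\[
\mathcal J=\E_{-2}+\E_{-1}+\E_1+\E_2+[\E_1,\E_{-1}]+[\E_2,\E_{-2}]
\]
is an ideal. Its orthogonal complement $\mathcal J^\perp$ with respect to $\kappa$ is therefore an ideal as well. We shall prove that every $B_i$ lies in $\mathcal J^\perp$.

By Proposition \ref{prop:one}, each $U\in\E_1$ has order at most one and a symbol of the form \eqref{eq:u}. We also recall that $\E_{-1}=[N,\E_1]$.

\emph{First step.} We show that every function $\ell\in\E_1$ satisfies $\kappa(\ell,\E)=0$. Let $U\in\E_1$. The function $\varphi=[U,\ell]=v\cdot\nabla_x\ell$ belongs to $\E_2$, so
\[
v\cdot\nabla_x\varphi=[U,\varphi]\in\E_3=0 .
\]
Along a solution of $\dot x=v(x)$ we thus have $\ell(x_t)=\ell(x_0)+t\varphi(x_0)$. Such a solution stays on a sphere for all times, and hence $\varphi=0$. By invariance, $\kappa(\ell,[N,U])=\kappa([U,\ell],N)=0$. Since $\ell$ can pair only with $\E_{-1}$, the claim follows.

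In particular $\alpha_i\cdot x\in\mathcal J^\perp$. The function $s_i^x\cdot x=[s_i^x\cdot\nabla_x,q]$ belongs to $\E_1$, so we also have $s_i^x\cdot\nabla_x=[N,s_i^x\cdot x]\in\mathcal J^\perp$.

\emph{Second step.} Let $P=s\cdot\nabla_y+\chi_i(0,y)$, with $s=s_i^y$, be the component of $B_i$ of weight zero. For $U\in\E_1$, the operator $U'=[P,U]\in\E_1$ has symbol $(K(x)s)\cdot\zeta$. Since $[U,U']\in\E_2$ is a function, its symbol of order one vanishes. This means that
\[
\big((v\cdot\nabla_x)K\big)s-K^2s=0 .
\]
We take the scalar product with $s$. By antisymmetry we get $|Ks|^2=0$, so $U'$ is a function. The first step now gives
\[
\kappa(P,[U,U^-])=\kappa(U',U^-)=0\qquad\text{for all }U^-\in\E_{-1}.
\]
Moreover, $P$ commutes with $\E_2$, whose elements are functions of $x$ alone. Hence $P$ is also orthogonal to $[\E_2,\E_{-2}]$. Since $P$ has weight zero, we conclude that $P\in\mathcal J^\perp$.

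\emph{Third step.} By \eqref{eq:B}, Proposition \ref{prop:noquad} and the first two steps, all the $B_i$ belong to $\mathcal J^\perp$. The quotient $\E/\mathcal J^\perp$ is then generated by the class of $L$, so it is abelian. It follows that $Z=[N,q]\in\mathcal J^\perp$. But $Z\in\mathcal J$, and
\[
\kappa(Z,Z)=\sum_jj^2\dim\E_j>0 .
\]
This is the required contradiction. The last assertion holds because $B_i=h_i$ when $\bar\sigma=0$.
\end{proof}

\subsection{Finite-dimensional realizations of the Kolmogorov equation}
We now translate Theorem \ref{thm:mitter} into a statement about the operator \eqref{eq:kolm}. The argument is a version of the classical homomorphism principle (see \cite{Mar}).

\begin{definition}
A \emph{finite-dimensional realization at} $\mu\in\Mp$ consists of a finite-dimensional smooth manifold $\Theta$, possibly with boundary, smooth vector fields $v_0,\dots,v_m$ on $\Theta$, and a family $(\mu_\theta)_{\theta\in\Theta}$ in $\Mp$ that contains $\mu$. We require that, for every $\psi\in\mathrm C_c^\infty(\R^d)$, the map $\theta\mapsto\mu_\theta(\psi)$ be smooth and satisfy
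\[
v_0\,\mu_\theta(\psi)=\mu_\theta(L\psi),\qquad v_i\,\mu_\theta(\psi)=\mu_\theta(B_i\psi),\quad i=1,\dots,m .
\]
\end{definition}

By \eqref{eq:horm}, the restriction of $\mathcal L$ to such a family is the finite-dimensional operator $v_0+\frac12\sum_iv_i^2$. Time may be one of the coordinates on $\Theta$.

\begin{corollary}\label{cor:real}
Let Hypotheses \ref{hp} hold, with $\bar\sigma=0$ and $h$ not affine. Then there is a dense $G_\delta$ subset of $\Mp$, for the weak topology, at whose points there is no finite-dimensional realization.
\end{corollary}

\begin{proof}
For $P\in\E$, let $\mu P$ be the distribution $\psi\mapsto\mu(P\psi)$. Suppose that there is a realization at $\mu=\mu_{\theta_0}$. Taking brackets, we find for each $P\in\E$ a vector field $v$ on $\Theta$ such that $v\,\mu_\theta(\psi)=\mu_\theta(P\psi)$ for all $\psi$. The distribution $\mu P$ is determined linearly by $v(\theta_0)$. Hence $\dim\{\mu P:P\in\E\}\le\dim\Theta$.

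By Theorem \ref{thm:mitter}, $\E$ is infinite-dimensional. Given $n$, take linearly independent $P_1,\dots,P_n\in\E$. Their independence is witnessed by the values of their coefficients at finitely many points. If $\nu$ is the sum of the Dirac masses at these points, then $\nu P_1,\dots,\nu P_n$ are linearly independent. So there are $\psi_1,\dots,\psi_n\in\mathrm C_c^\infty(\R^d)$ with $\det(\nu(P_j\psi_l))\ne0$.

The set $O_n=\{\mu:\det(\mu(P_j\psi_l))\neq0\}$ is weakly open. It is dense, because for every $\mu$ it contains $\mu+\varepsilon\nu$ for all but finitely many $\varepsilon>0$. Since $\Mp$ is a Polish space, $\bigcap_nO_n$ is a dense $G_\delta$ set. There is no realization at any of its points.
\end{proof}

\section{Classification for Lipschitz coefficients}\label{sec:class}

In this last section we determine all the finite-dimensional estimation algebras under the usual Lipschitz condition on the coefficients. Given Euclidean coordinates $z=(x,y)\in\R^k\times\R^{d-k}$, where now $0\le k\le d$, we denote by $\mathfrak w$ the linear span of $1$, the $x_j$ and the $\partial_{x_j}$.

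\begin{theorem}\label{thm:class}
Let Hypotheses \ref{hp} hold. Suppose that $f$ is Lipschitz, and that either $\bar\sigma=0$ or $h$ is Lipschitz. Then $\E$ is finite-dimensional if and only if, in suitable Euclidean coordinates and after a gauge transformation,
\begin{equation}\label{eq:normal}
B_1,\dots,B_m\in\mathfrak w,\qquad L=Q+R(y)+M,
\end{equation}
where:
\begin{enumerate}
\item[a.] $Q=\frac12\Delta_x+\beta_1(x)\cdot\nabla_x+c_1(x)$, with $\beta_1$ affine and $c_1$ a polynomial of degree at most two;
\item[b.] $M=\frac12\Delta_y+\beta_2(y)\cdot\nabla_y+c_2(y)$, with $\beta_2$ and $c_2$ smooth;
\item[c.] $R(y)=\beta_3(y)\cdot\nabla_x+c_3(y)\cdot x$, with $\beta_3$ and $c_3$ smooth, commutes with $(\ad Q)^nB_i$ for all $n\geq0$ and all $i$.
\end{enumerate}
In this case $\E\subset\R L+\mathfrak w$. In particular, $\E$ is solvable, it has dimension at most $2d+2$, and its elements have order at most two.
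\end{theorem}

\begin{proof}
If \eqref{eq:normal} holds, then by induction $(\ad L)^nB_i=(\ad Q)^nB_i\in\mathfrak w$. Together with $1$, these operators span a space $\mathfrak h\subset\mathfrak w$ which is invariant under $\ad L$ and satisfies $[\mathfrak h,\mathfrak h]\subset\R$. Hence $\E\subset\R L+\mathfrak h$. This proves the sufficiency and the last assertions.

Conversely, let $\E$ be finite-dimensional. If $\bar\sigma=0$, then $h$ is affine by Theorem \ref{thm:mitter}. So in both cases $h$ and the drift $b$ in \eqref{eq:L} are Lipschitz. We set
\[
D=\nabla+b,\qquad\Omega_{jl}=[D_j,D_l]=\partial_jb_l-\partial_lb_j,\qquad\eta=\dv b+|b|^2-2c .
\]
Then $L=\frac12\sum_jD_j^2-\frac12\eta$, the matrix $\Omega$ is bounded, and $|\eta|\le C(1+|z|^2)$. For a constant vector $a$ and a function $\chi$, a direct computation gives
\begin{equation}\label{eq:rec}
[L,a\cdot D+\chi]=v\cdot D+\tfrac12\dv v+\tfrac12a\cdot\nabla\eta,\qquad v=\Omega a+\nabla\chi .
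\end{equation}

\emph{First step.} We show that, if $v\cdot p\in\G$, then the vector field $v$ is polynomial. For large $n$ we have $(\ad H)^n(v\cdot p)=(p\cdot\nabla)^n(v\cdot p)=0$. Taking $p=e_j$ and $p=e_j\pm e_l$, we obtain
\[
\partial_j^nv_j=0,\qquad(\partial_j^2-\partial_l^2)^nv_j=0 .
\]
Hence $v_j$ is annihilated by a power of each $\partial_l$, and it is a polynomial.

\emph{Second step.} We show by induction that $(\ad L)^nB_i=a_n\cdot D+\chi_n$, where $a_n$ is constant and $\chi_n$ is either Lipschitz or a constant-coefficient first derivative of $\eta$. For $n=0$ we have $a_0=s_i$ and $\chi_0=h_i-s_i\cdot b$.

Suppose that the claim holds for $n$, and let $v=\Omega a_n+\nabla\chi_n$. This field is polynomial by the first step. It is also the sum of a bounded field and of second derivatives of $\eta$. Integrating by parts, we see that $\int v(\lambda z)g(z)\,\de z$ stays bounded as $\lambda\to\infty$, for every $g\in\mathrm C_c^\infty(\R^d)$. Hence $v$ is constant, and \eqref{eq:rec} gives the claim for $n+1$.

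Let $\mathfrak h$ be the span of $1$ and of all the $(\ad L)^nB_i$. For every $a\cdot D+\chi\in\mathfrak h$, the field $\Omega a+\nabla\chi$ is constant, so $\nabla\chi$ is bounded. The bracket
\[
[a\cdot D+\chi,\,a'\cdot D+\chi']=a\cdot\Omega a'+a\cdot\nabla\chi'-a'\cdot\nabla\chi
\]
of two elements of $\mathfrak h$ is then a bounded function in $\E$. It is constant by Lemma \ref{lem:ocone}.

\emph{Third step.} Choose the coordinates so that the vectors $a$ occurring in $\mathfrak h$ fill the $x$-space. Pick elements $\partial_{x_j}+g_j\in\mathfrak h$, for $j=1,\dots,k$. Their brackets $\partial_{x_j}g_l-\partial_{x_l}g_j$ are constant. By the Poincar\'e lemma with parameter $y$, we can write $(g_j)_j=\Gamma x-\nabla_x\Lambda$, with $\Gamma$ a constant matrix and $\Lambda$ smooth. The gauge transformation given by $\Lambda$ turns these elements into $\partial_{x_j}+(\Gamma x)_j$.

If $\chi\in\mathfrak h$ is a function, then $\nabla\chi$ is the vector field of $[L,\chi]\in\mathfrak h$. So $\chi$ is an affine function of $x$. Thus, in the new gauge, $\mathfrak h\subset\mathfrak w$.

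Write $L=\frac12\Delta+b\cdot\nabla+c$ in this gauge. For each $j$ we have
\[
[L,\partial_{x_j}+(\Gamma x)_j]=-(\partial_{x_j}b)\cdot\nabla-\partial_{x_j}c+\big(\Gamma(\nabla_x+b^x)\big)_j\in\mathfrak w .
\]
The first-order terms show that $\nabla_xb^y=0$ and that $\nabla_xb^x$ is constant. The terms of order zero then show that $\nabla_x^2c$ is constant. Hence $L=Q+R(y)+M$ with operators of the stated form, and we can arrange that $R(0)=0$.

Finally, let $P\in\mathfrak h$. The bracket $[R(y),P]=[L,P]-[Q,P]$ belongs to $\mathfrak w$. It is also a function of $y$ alone that vanishes at $y=0$, so it is zero. Therefore $\ad L=\ad Q$ on $\mathfrak h$, and condition c.\ follows.
\end{proof}

\begin{remark}
For $\bar\sigma=0$ and $k=d$, the normal form \eqref{eq:normal} describes the filters of \cite{Ya}, which include the Kalman--Bucy and Bene\v s filters. The terms $R(y)$ and $M$ account for the remaining algebras with Lipschitz coefficients.
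\end{remark}

\begin{example}\label{ex:twist}
The Lipschitz condition cannot be dropped from Theorem \ref{thm:class}. Take $d=3$, $m=1$, $\bar\sigma=0$, $h(z)=z_1$ and $f(z)=(0,-z_1z_3,z_1z_2)$. With $J=z_2\partial_3-z_3\partial_2$, we have $L=\frac12\Delta+z_1J-\frac12z_1^2$, and
\[
[L,z_1]=\partial_1,\qquad[L,\partial_1]=z_1-J,\qquad[L,J]=0 .
\]
Thus $\E$ is spanned by $L,z_1,\partial_1,J,1$. All its functions are affine, in agreement with Theorem \ref{thm:mitter}. However, the symbol of $J$ has non-constant coefficients, so no gauge transformation brings $\E$ into the form \eqref{eq:normal}.
\end{example}

\end{document}
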